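# Initialization-free Endpoint-local Algorithms for Graphical Balanced Allocation and Application to Clock Synchronization in Gossip Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies graphical balanced allocation with purely local decisions. Each ball arrives at a uniformly random edge of a $d$-regular graph with $n$ vertices and must be placed at one of its endpoints. Only these two endpoints may exchange information. On the cycle, polylogarithmic load gaps were known only for strategies that use further information, while monotone rules based on the two endpoint loads have a polynomial gap. We show that locality is not the obstacle. Using integral states and projection, we construct two endpoint-local algorithms with $O(d\log n)$ registers per vertex. The first needs no clock and has gap $O(d\log^2 n)$ on every connected graph. The second reads the index of the current ball and has gap $O((d/k)\log^3 n)$ on every $k$-edge-connected graph, within a polylogarithmic factor of the best global strategy. Both guarantees hold for an arbitrary number of balls and recover from arbitrary initial loads. The first algorithm also synchronizes gossip clocks with error $O(\log n)$ on every bounded-degree regular graph, which is optimal.

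## 1. Introduction

Randomized balanced allocation is a basic model of resource allocation in computing and communication networks. Placing each ball in the lighter of two random bins keeps the loads close together (Azar et al., 1999). In a network, the two available bins are the endpoints of a random edge. This is the graphical process of Kenthapadi and Panigrahy (2006). Its performance is measured by the *gap* between the largest and smallest loads.

The greedy rule needs only the loads of the two endpoints. Peres et al. (2015) proved that its gap is logarithmic on expanders, but their bound on the cycle is $O(n\log n)$. Okechukwu (2026a) showed that every fixed rule that is monotone in the two endpoint loads has a polynomial gap on the cycle, even with edge-dependent thresholds and randomization. When the endpoints may average their loads, the known bounds on the cycle are still of order $\sqrt n$ (Alistarh et al., 2020; Kraizberg, 2026).

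Non-local information changes the picture. Bansal and Feldheim (2022) compared the average loads of large vertex sets and obtained gap $O((d/k)\log^4 n\log\log n)$ on $d$-regular, $k$-edge-connected graphs. They also proved the lower bound $\Omega(d/k+\log n)$. Okechukwu (2026b) sharpened these results, with an $O(\log^2 n)$ strategy for the cycle. The distributed implementation of Bansal and Feldheim sends additional messages, which are not confined to the sampled edge.

These works leave open whether the two endpoints alone can achieve a polylogarithmic gap. The difficulty is that information then moves no faster than the balls arrive. Reports from distant vertices are stale, and all loads grow while a report travels. To our knowledge, no endpoint-local strategy with a subpolynomial gap was known, even on the cycle.

Our use of local auxiliary states follows the distributed resource allocation algorithms of Yi, Hong and Liu (2016). There, a local price and an integral state are driven by the resource mismatch. The integral state converges to a description of the flow that carries the local surpluses. A projection enforces the local feasibility constraints, and the global constraint need not hold initially. Our algorithms have analogous components at every spatial scale, with the choice between two endpoints as the feasibility constraint.

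The objective of this paper is to answer the above question affirmatively. The contributions are as follows.

- A projected proportional-integral (PI) algorithm achieves gap $O(d\log^2 n)$ on every connected $d$-regular graph, without any clock (Theorem 3.1). On the cycle, this matches the bound that Okechukwu (2026b) obtained with global information.
- If each ball shows its index, a second algorithm achieves gap $O((d/k)\log^3 n)$ (Theorem 4.2). Hence locality costs at most a polylogarithmic factor on every regular graph.
- The first algorithm yields gossip clocks with the optimal error $\Theta(\log n)$ on every connected regular graph of bounded degree (Theorem 5.1).

Section 2 gives the preliminaries and formulates the problem. Sections 3 and 4 present and analyze the two algorithms. Section 5 treats clock synchronization, and Section 6 concludes.

*Notations:* $\delta_v$ is the unit vector at $v$, $1_S$ is the indicator of $S$, $\bar x$ is the average entry of $x$, and $P_\Omega$ is the nearest-point projection onto $\Omega$. We fix $A\ge1$ and assume that $n$ is large in terms of $A$. The constant $C$ depends only on $A$ and may change from line to line. Exponents written $n^{O(1)}$ are absolute. "With high probability" (w.h.p.) means that the failure probability is below any prescribed power of $1/n$, provided $C$ is large enough.

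## 2. Preliminaries and problem formulation

### 2.1. Probability

We use two known results.

**Lemma 2.1** (Freedman, 1975). *Let $X_s$ be martingale differences with $|X_s|\le M$, whose conditional variances sum to at most $\sigma^2$. Then, for $w>0$,*
$$\Pr\Big\{\Big|\sum_s X_s\Big|>2\sigma\sqrt w+Mw\Big\}\le 2e^{-w}.$$

**Lemma 2.2** (Karger, 1999). *There is an absolute constant $C_1$ with the following property. If each edge of a $k$-edge-connected graph on $n$ vertices is kept independently with probability at least $C_1\log n/k$, the resulting graph is connected with probability at least $1-n^{-3}$.*

### 2.2. Graph theory

Let $\mathcal G=(V,E)$ be a connected $d$-regular graph with $n$ vertices and $m=nd/2$ edges. Fix a rooted spanning tree and its depth-first walk $w_0,\dots,w_{2n-2}$. The positions $j$ of the walk are called *sites*, and $w_j$ *hosts* site $j$. *Link* $i$ joins sites $i-1$ and $i$. Each tree edge carries two links, and each vertex hosts at most $d+1$ sites.

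As in Sekanina (1960), mark the first visit of each vertex of even depth and the last visit of each vertex of odd depth. Any three consecutive sites contain a marked one, as the two moves between them show:

- Down-down gives two first visits of opposite parity.
- Up-up gives two last visits of opposite parity.
- Down-up passes through a leaf.
- Up-down gives a last visit and a first visit of equal parity.

Order $V$ by the marked sites and halve it recursively, as evenly as possible. The resulting sets with at least two vertices are the *blocks*. For a block $B$ of size $\ell=\ell_B$, with halves $B'$ and $B''$, put
$$\chi_B=\frac{1_{B'}}{|B'|}-\frac{1_{B''}}{|B''|},\qquad \omega_B=\frac{|B'||B''|}{\ell}.$$
Then $|\chi_B|\le3/\ell$, $\omega_B\le\ell$ and $|\omega_B\chi_B|\le1$. The $\chi_B$ form an orthogonal basis of the zero-sum vectors, so
$$x(v)-\bar x=\sum_{B\ni v}\omega_B\chi_B(v)\langle\chi_B,x\rangle. \tag{1}$$
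Balancing such Haar contrasts is also the basis of Bansal and Feldheim (2022).

The sites of $B$ run from its first to its last marked site. They are joined by $h<3\ell$ links, and their hosts form a set $V_B$ with $|V_B|\le3\ell$. Let $\psi_B(i)$ be the sum of $\chi_B(v)$ over the vertices whose marked site precedes link $i$. Then $0\le\psi_B\le1$, and $\psi_B$ vanishes outside the links of $B$. Moreover, $\psi_B(j+1)-\psi_B(j)$ equals $\chi_B(w_j)$ if $j$ is marked, and is zero otherwise. Summation by parts gives
$$\sum_i\psi_B(i)\,(\delta_{w_{i-1}}-\delta_{w_i})=\chi_B. \tag{2}$$

A *chain* is a nested family of distinct blocks. Each block in a chain has at most $2/3$ of the size of the previous one. The blocks containing a given vertex, or a given link, form a chain.

### 2.3. Problem formulation

At step $t=1,2,\dots$, an edge $e_t$ is sampled and one ball must be placed at one of its endpoints. Let $x_t(v)$ be the load of $v$ after step $t$, and put $\operatorname{gap}(t)=\max_v x_t(v)-\min_v x_t(v)$. The initial loads are arbitrary integers, each known only to its own vertex.

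**Assumption 1.** The graph $\mathcal G$ is simple, $d$-regular and $k$-edge-connected, with $k\ge1$.

**Assumption 2.** The edges $e_t$ are independent and uniformly distributed on $E$.

Each vertex has a memory containing its load, some registers, and fixed labels computed beforehand from $\mathcal G$. A strategy is *endpoint-local* if only the two endpoints of $e_t$ are active at step $t$. They read their two memories, toss coins, place the ball, and rewrite these two memories. The strategy is *indexed* if they are also told $t$, and *index-free* otherwise.

> **Local Graphical Allocation (LGA).** Find an endpoint-local strategy for which $\operatorname{gap}(t)$ is small with high probability, uniformly in $t$.

## 3. Projected PI algorithm for LGA

The algorithm has one parameter $K$, with $d\le K\le n^3$. For each block, put
$$W_B=K\ell_B+\log n,\qquad \epsilon_B=1/W_B.$$

Each vertex keeps two counters $D^1(v)$ and $D^2(v)$, initially $x_0(v)$ and $0$. For every block there are two copies of a pipeline, and copy $c$ measures $D^c$. In each copy:

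- Every site has a flag, full or empty, and a register $y$. The first site is always full and has $y=0$. The last site is always empty, and the others start empty.
- Every link $i$ has a register $q_i$, held by both of its endpoints.
- The last site holds a price $\lambda$ and an integral state $z$.

Every link also holds a cumulative flow $f_i$. All these registers start at zero. Each vertex therefore has $O(d\log n)$ registers.

> **Projected PI algorithm at step $t$**
>
> 1. Draw a uniform color $c\in\{1,2\}$ and add $1/2$ to $D^c$ at both endpoints of $e_t$.
> 2. If $e_t$ is not a tree edge, alternate its balls between its endpoints and stop. Otherwise choose one of its two links uniformly, and call it $i$.
> 3. Consider copy $3-c$ of each block containing link $i$, and write $D=D^{3-c}$. If site $i-1$ is full and site $i$ is empty, the link *operates*. The full flag moves to site $i$, and
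> $$y_i\leftarrow y_{i-1}+\psi_B(i)\big(D(w_{i-1})-D(w_i)\big).$$
> If $i$ is not the last link of $B$, the operation sets $q_i\leftarrow q_{i+1}$. If it is the last link, the operation sets
> $$\lambda\leftarrow(1-\epsilon_B)^2\lambda+\epsilon_B(y_i-z),\qquad z\leftarrow z+\epsilon_B\lambda,\qquad q_i\leftarrow z.$$
> 4. Let $H_i$ be the sum of $\omega_B\psi_B(i)q_i$ over both copies of all blocks containing link $i$. Set
> $$f_i\leftarrow P_{\{f_i-1/2,\;f_i+1/2\}}(H_i),$$
> breaking ties arbitrarily. Place the ball at $w_i$ if $f_i$ increased, and at $w_{i-1}$ otherwise.

The algorithm is endpoint-local and index-free. Its design can be understood as follows.

By (2), a packet crossing $B$ would measure $\langle\chi_B,D\rangle$ if it crossed instantaneously. It uses only differences across edges, so the common growth of the counters cancels. Its travel time produces an error of order $\sqrt\ell$. Since a site holds at most one packet, different packets wait there at disjoint times, and these errors average out.

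The $(\lambda,z)$ update resembles a one-mode version of the PI dynamics of Yi et al. (2016). It averages the packets, and its second order makes $H_i$ move slowly enough for the projection to follow. The colors make the timing of each copy independent of the data that it measures. The flags act as a handshake synchronizer (Awerbuch, 1985).

**Theorem 3.1.** *Under Assumptions 1 and 2, let $K=C_0d\log^2n$, with $C_0$ large enough in terms of $A$. Then, for every $t\ge n^C\operatorname{gap}(0)$,*
$$\Pr\{\operatorname{gap}(t)>Cd\log^2n\}\le n^{-A}.$$
*In particular, this holds for every $t$ if the initial loads are equal.*

We first analyze one copy of one block, with $x_0=0$. Renumber its sites $0,\dots,h$ and its links $1,\dots,h$. Let $T_i(r)$ be the step of the $r$th operation of link $i$, and let $r_i(t)$ count its operations up to step $t$. Operations of adjacent links alternate, so
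$$T_i(r)<T_{i+1}(r)<T_i(r+1),\qquad 0\le r_i-r_{i+1}\le1.$$

Let $y(r)$ be the value of the $r$th packet on reaching site $h$. Let $z(r)$ be the resulting integral state, with $z(r)=0$ for $r\le0$. Induction gives
$$q_i=z(a_i),\qquad a_i=r_i-h+i,\qquad a_{i+1}-a_i\in\{0,1\},\qquad r_h-h\le a_i\le r_h. \tag{3}$$

Eliminating $\lambda$ gives $z(r)=2(1-\epsilon)z(r-1)-(1-\epsilon)^2z(r-2)+\epsilon^2y(r)$. Hence
$$z(a)=\sum_{r\ge1}b(a-r)y(r),\qquad b(j)=\epsilon^2(j+1)(1-\epsilon)^j\quad(j\ge0),$$
with $b(j)=0$ for $j<0$. The weights $b(j)$ sum to one, and for every integer $j$,
$$b(j)\le C\epsilon e^{-\epsilon j/2},\qquad |b(j)-b(j-1)|\le C\epsilon^2e^{-\epsilon j/2},\qquad \sum_{j'\ge j}b(j')\le Ce^{-\epsilon j/2}. \tag{4}$$

At each step, a given link is *activated*, meaning chosen with the color that drives this copy, with probability $p=1/(2nd)$. Let $u_B(s,t)=r_h(t)-r_h(s-1)$. The next lemma is a delay-sequence argument of the kind used in packet routing (Ranade, 1991).

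**Lemma 3.2.** *For $w\ge0$ and $\Delta=t-s+1\ge1$,*
$$\Pr\{u_B(s,t)<p\Delta/16-h-w\}\le e^{4-4w-p\Delta/4}.$$

**Proof:** Put $j=\lceil p\Delta/16-h-w\rceil$. We may assume $j\ge1$.

Operation $(i,r)$ becomes possible after $(i-1,r)$ and $(i+1,r-1)$, whenever these exist. If $h=1$, it becomes possible after $(1,r-1)$. It then occurs at the next activation of link $i$.

Start from operation $(h,r_h(s-1)+j)$. Move repeatedly to the later of its predecessors, until reaching an operation that was already possible at step $s$. Each move decreases $2r+i$, and every operation visited has $r>r_h(s-1)$. The resulting sequence of links therefore has length at most $M=2j+h$. There are at most $2^M$ candidate sequences.

If $u_B(s,t)<j$, one candidate is not a subsequence of the activations in steps $s,\dots,t$. For a fixed candidate, this has probability at most
$$\Pr\{\mathrm{Bin}(\Delta,p)<M\}\le e^{M-p\Delta/2}.$$
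The union bound gives $e^{2M-p\Delta/2}$, and $2M\le p\Delta/4-4w+4$. □

Let $\mathcal S$ be generated by all colors, all link coins, and the edges of the steps whose color drives this copy. All times $T_i(r)$ are $\mathcal S$-measurable. Write $D_t=\sum_{s\le t}\nu_s$. Here $\nu_s=\frac121_{e_s}$ if step $s$ has the measured color, and $\nu_s=0$ otherwise.

Given $\mathcal S$, the $\nu_s$ are independent. By regularity, every zero-sum vector $g$ satisfies
$$\mathbb E[\langle g,\nu_s\rangle\mid\mathcal S]=0,\qquad \mathbb E[\langle g,\nu_s\rangle^2\mid\mathcal S]\le\|g\|_2^2/n. \tag{5}$$

A *$B$-term at time $t$* is a sum $\sum_{s\le t}\langle g_s,\nu_s\rangle$ in which each $g_s$ is $\mathcal S$-measurable, has zero sum, is supported on $V_B$, and satisfies
$$\|g_s\|_\infty\le C\ell_B^{-1}e^{-\epsilon_Bu_B(s,t)/2}.$$
In the next two lemmas, $C$ does not depend on $K$.

**Lemma 3.3.** *Let $a$ be $\mathcal S$-measurable, with $r_h(t)-h\le a\le r_h(t)$. Then*
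$$\langle\chi_B,D_t\rangle-z(a)\qquad\text{and}\qquad K\omega_B\big(z(a)-z(a-1)\big)$$
*are $B$-terms at time $t$.*

**Proof:** We have $y(r)=\sum_s\langle\pi_r(s),\nu_s\rangle$, where
$$\pi_r(s)=\sum_{i:\,T_i(r)\ge s}\psi(i)(\delta_{w_{i-1}}-\delta_{w_i}).$$
These vectors have zero sum and are supported on $V_B$. Fix $s\le t$, and put $\rho=r_h(s-1)$ and $u=u_B(s,t)$. There are three kinds of packets at step $s$:

- If $r\le\rho$, then $\pi_r(s)=0$.
- If packet $r$ has not yet left site $0$, then $\pi_r(s)=\chi$ by (2).
- The remaining packets have $\rho<r<\rho+h$ and wait at distinct sites.

Suppose packet $r$ waits at site $j$. Summation by parts shows that $\pi_r(s)$ is $\psi(j+1)\delta_{w_j}$ plus the restriction of $\chi$ to the vertices marked after $j$. Thus $|\pi_r(s)-\chi|\le\delta_{w_j}+|\chi|$ entrywise.

A vertex hosts at most $d+1$ sites, and $h\|\chi\|_\infty\le9$. For any finitely supported weights $\beta$, it follows that
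$$\Big\|\sum_{r\ge1}\beta(r)\pi_r(s)-\chi\sum_{r>\rho}\beta(r)\Big\|_\infty\le(d+10)\max_{\rho<r<\rho+h}|\beta(r)|. \tag{6}$$
We will use $d+10\le6K$, $K\epsilon\le1/\ell$, $\epsilon h\le3$ and $a-\rho\ge u-h$.

Take $\beta(r)=b(a-r)$. By (4) and (6), the coefficient of $\nu_s$ in the first quantity has supremum norm at most
$$\frac3\ell\sum_{j\ge a-\rho}b(j)+CK\epsilon e^{-\epsilon u/2}\le\frac C\ell e^{-\epsilon u/2}.$$

Next take $\beta(r)=b(a-r)-b(a-r-1)$, for which $\sum_{r>\rho}\beta(r)=b(a-\rho-1)$. The coefficient of $\nu_s$ in $z(a)-z(a-1)$ is then bounded by $C\epsilon\ell^{-1}e^{-\epsilon u/2}$. Since $K\omega\epsilon\le1$, the second claim follows. □

**Lemma 3.4.** *Every $B$-term $X_B$ satisfies $\mathbb EX_B^2\le n^{O(1)}$. For a fixed chain of blocks, and $B$-terms at the same time and in the same copy, w.h.p.*
$$\Big|\sum_BX_B\Big|\le C\sqrt{dK}\,\log n.$$

**Proof:** By (5), $\mathbb EX_B^2\le C\sum_{s\le t}\mathbb Ee^{-u_B(s,t)/W_B}$. Lemma 3.2 with $w=0$ bounds this by $CW_B/p\le n^{O(1)}$.

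For the second claim, apply Lemma 3.2 with $w=C\log n$ and sum over $s$ and $B$. Since $W_B\ge\max(h/3,\log n)$, the following $\mathcal S$-measurable event holds w.h.p.:
$$e^{-\epsilon_Bu_B(s,t)/2}\le Ce^{-p(t-s)/(32W_B)}\qquad\text{for all }s\le t\text{ and all }B.$$
On this event, the conditional variance of $\sum_BX_B$ is at most
$$\frac Cn\sum_{s\le t}\Big(\sum_B\ell_B^{-1/2}e^{-p(t-s)/(32W_B)}\Big)^2
\le\frac C{np}\sum_{B,\tilde B}\frac{\min(W_B,W_{\tilde B})}{\sqrt{\ell_B\ell_{\tilde B}}}
\le Cd\sum_B\frac{W_B}{\ell_B}\le CdK\log n.$$
The last two inequalities use the geometric decrease of sizes along a chain. The contribution of each step is bounded by $C\sum_B1/\ell_B\le C$. Lemma 2.1 completes the proof. □

**Proof of Theorem 3.1:** In Steps 1–3, assume $x_0=0$. Within a block, use the convention $q_{h+1}=q_h$.

*Step 1: local estimates of the average.* If $v\in B$ is marked at site $j$, let $q_B^c(v)$ be $q_{j+1}$ in copy $c$ of $B$. Vertex $v$ holds this register. Define
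$$\theta_t(v)=\sum_{c=1}^2\Big(D_t^c(v)-\sum_{B\ni v}\omega_B\chi_B(v)q_B^c(v)\Big). \tag{7}$$
The averages of $D^1_t$ and $D^2_t$ add up to $\bar x_t$. Hence (1) gives
$$\theta_t(v)-\bar x_t=\sum_{c=1}^2\sum_{B\ni v}\omega_B\chi_B(v)\big(\langle\chi_B,D^c_t\rangle-q_B^c(v)\big).$$
By (3) and Lemmas 3.3 and 3.4, w.h.p.
$$\max_v|\theta_t(v)-\bar x_t|\le C\sqrt{dK}\,\log n. \tag{8}$$

*Step 2: the projection follows its target.* Let $N_i(s,t)$ count the steps in $(s,t]$ at which link $i$ is chosen. We claim that w.h.p.
$$|H_i(t)-H_i(s)|\le N_i(s,t)/4\qquad\text{for all }i\text{ and all }s<t. \tag{9}$$

First consider long intervals. The change of a register $q_i$ between $s$ and $t$ is the difference of two $B$-terms, plus $\langle\chi_B,D_t-D_s\rangle$. Apply Chebyshev's inequality and Lemma 3.4 to the $B$-terms, and Lemma 2.1 to the last term. This gives
$$\Pr\{|H_i(t)-H_i(s)|>p(t-s)/4\}\le n^{O(1)}/(t-s)^2.$$
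Since $N_i(s,t)$ is binomial with mean $2p(t-s)$, the same bound holds for $\Pr\{N_i(s,t)<p(t-s)\}$. Summing over $s$ proves (9) for $t-s>T_0$, where $T_0$ is a sufficiently large power of $n$.

Now consider the last $T_0$ steps. The target $H_i$ changes only when link $i$ is chosen. By (3) and Lemma 3.3, a single change is $1/K$ times a sum of $B$-terms along a chain. Lemma 3.4 bounds all these changes w.h.p. by $C\sqrt{d/K}\log n$. This is at most $1/4$ when $C_0$ is large, which proves (9).

Suppose that $H_i(t)-f_i(t)>1/2$. Let $s$ be the last earlier time at which this difference was at most $1/2$. At every choice of link $i$ in $(s,t]$, the projection increased $f_i$ by $1/2$. Therefore $H_i(t)-H_i(s)>N_i(s,t)/2$, contrary to (9). The opposite sign is symmetric, so
$$|H_i(t)-f_i(t)|\le1/2\qquad\text{for all }i. \tag{10}$$

*Step 3: the loads follow the estimates.* On a non-tree edge, each endpoint's share is within $1/2$ of half the balls. Take $f$ and $H$ to be zero on nonexistent links. By (10),
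$$x_t(v)=D_t^1(v)+D_t^2(v)+\sum_{j:\,w_j=v}(H_j-H_{j+1})+O(d).$$
One copy of one block contributes to $H_j-H_{j+1}$ the amount
$$-\omega\big(\psi(j+1)-\psi(j)\big)q_{j+1}+\omega\psi(j)(q_j-q_{j+1}).$$
The first terms, together with the counters, sum to $\theta_t(v)$.

For each site and copy, the second terms form $1/K$ times a sum of $B$-terms along a chain, again by (3). Their sum is w.h.p. at most $1/4$ in absolute value. Thus $x_t(v)=\theta_t(v)+O(d)$, and (8) gives the required gap.

*Step 4: arbitrary initial loads.* Equal initial loads cancel in all differences, so assume $\operatorname{gap}(0)\ge1$. The pipelines are linear and their timing does not depend on the loads. In copy 1, the initial loads add to $z(a)$ the quantity
$$\langle\chi,x_0\rangle\Big(1-\sum_{j\ge a}b(j)\Big),\qquad |\langle\chi,x_0\rangle|\le\operatorname{gap}(0).$$

Let $t\ge n^C\operatorname{gap}(0)$, with $n^C\ge2T_0$. By Lemma 3.2, w.h.p. all indices $a$ used from step $t/2$ onward exceed $pt/64$. By (4), the added quantity then differs from $\langle\chi,x_0\rangle$ by at most $n^{-3}$. Its effect on (8), on Step 3, and on the increments of $H_i$ after step $t/2$ is therefore $o(1)$.

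For $s<t/2$, its effect on $H_i(t)-H_i(s)$ is at most $n^2\operatorname{gap}(0)\le p(t-s)/4$. Hence (9) holds with $1/2$ in place of $1/4$, which still implies (10). □

**Remark 3.5.** The relation to earlier work is as follows.

- Theorem 3.1 is consistent with the lower bound of Okechukwu (2026a), because our decisions use the registers as well as the loads.
- As in Yi et al. (2016), initialization is purely local. No vertex needs the initial average, and the initial loads need not be balanced.
- Real registers are used only for convenience. The filter is linear and stable, with gains bounded by $n^{O(1)}$. Rounding its operations to $O(\log n)$ fractional bits changes $H_i$ and $\theta$ by $o(1)$.

## 4. Indexed projected algorithm for LGA

The preceding algorithm uses one spanning tree, so it does not benefit from large edge connectivity. To obtain the factor $d/k$, we route through many subgraphs and use the ball index to schedule the flows.

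Put $\kappa=\max\{1,\lfloor k/(C_1\log n)\rfloor\}$, enlarging $C_1$ if necessary. Let $\ell_j=2^{j-1}d$ for $j=1,\dots,J$, where $J$ is the first index with $\ell_J>n/2$. The following construction is related to the low-diameter random subgraphs of Chandra et al. (2024).

**Lemma 4.1.** *There are edge-disjoint spanning subgraphs $\mathcal G_1,\dots,\mathcal G_\kappa$ with the following property. For every $i$ and $j$, the set $V$ has a partition into clusters of sizes between $\ell_j$ and $3\ell_j$. These clusters are contained in edge-disjoint subtrees of $\mathcal G_i$, one per cluster, each of diameter $O(\ell_j\log n/d)$.*

**Proof:** We first find connected subgraphs in which every ball of radius $R=\lceil\log_2n\rceil$ has at least $d/2$ vertices. If $\kappa=1$, take $\mathcal G$. Otherwise assign the edges independently and uniformly to the $\kappa$ subgraphs. Lemma 2.2 gives connectivity.

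Explore one subgraph from a vertex by breadth-first search. While fewer than $d/2$ vertices are discovered, the current vertex has at least $d/2$ unexamined edges to undiscovered vertices. At least two are retained with probability $1-n^{-5}$. Thus the layers double until $d/2$ vertices are found. A union bound shows that suitable subgraphs exist.

Fix a subgraph and $\ell=\ell_j\le n$, and put $r=3R\lceil2\ell/d\rceil$. Every ball of radius $r$ has at least $\ell$ vertices. Indeed, either it is all of $V$, or it contains $\lceil2\ell/d\rceil$ disjoint balls of radius $R$ centered along a geodesic.

Choose a maximal set of centers at pairwise distances greater than $2r$, and grow a breadth-first forest from them. Each tree has depth at most $2r$ and at least $\ell$ vertices.

While a tree has at least $3\ell$ unassigned vertices, take a deepest vertex $u$ whose subtree contains at least $\ell$ of them. From $u$ and its child subtrees, select pieces containing between $\ell$ and $2\ell$ unassigned vertices in total. Make these vertices a cluster, with its tree formed by $u$ and the selected subtrees. Delete those subtrees and their edges to $u$. The vertices left at the end form the last cluster. □

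Let $Q_{ij}$ be the matrix that averages over these clusters, and put $Q_j=\kappa^{-1}\sum_iQ_{ij}$. Each $Q_j$ is symmetric and doubly stochastic, and
$$\|Q_j\delta_v\|_2^2\le1/\ell_j. \tag{11}$$
Moreover, $Q_J$ averages over all of $V$. Set
$$K=\lceil C_0(d/\kappa)^2\log^2n\rceil,\qquad \tau_j=Kn\ell_j.$$
Time is divided into *periods* of $T$ steps, where $T$ is the least multiple of $2\tau_J$ above $n^8$. For each level $j$, a period is divided into *epochs* of $\tau_j$ steps.

Each vertex splits its surplus as
$$x_t(v)-t/n=\lambda(v)+z(v).$$
The residual $\lambda$ is handled by proportional feedback. The integral state $z$ accumulates the residuals and is changed by scheduled flows. It consists of an initial part and several batches.

> **Indexed projected algorithm in one period**
>
> 1. *Start.* Clear the registers. Set $\lambda=0$, and let the current surplus $z^0$ be the initial part of $z$.
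> 2. *Integration.* At the end of each level-1 epoch, hand $\lambda$ to level 1 and reset it to zero.
> 3. *Batches.* Everything handed to level $j$ during one of its epochs forms a batch $a$. In the next epoch, the cluster trees compute its partial sums by an upward and a downward pass. In the following epoch, constant scheduled flows move $a$ linearly to $Q_ja$. If $j<J$, this vector is then handed to level $j+1$.
> 4. *Initial part.* In the first half of the period, a spanning tree computes the partial sums and the gap $G$ of $z^0$. In the second half, constant flows on this tree move $z^0$ linearly to $z^0-\vartheta(z^0-\bar z^0)$. Here $\vartheta=\min\{1,\Theta/G\}$ and $\Theta=T/(16mn)$.
> 5. *Projection.* Let $F_{uv}$ be the total scheduled flow per step from $u$ to $v$. When $uv$ is sampled, place the ball at $v$ with probability
> $$\frac12+P_{[-1/2,1/2]}\Big(\frac{\lambda(u)-\lambda(v)}K+mF_{uv}\Big).$$

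The flows in step 3 are explicit. Suppose that edge $uv$ of a cluster tree separates the part $X'$ of cluster $X$, on the side of $u$, from the rest. Its scheduled flow per step is
$$\frac{\langle\phi,a\rangle}{\kappa\tau_j},\qquad \phi=1_{X'}-\frac{|X'|}{|X|}1_X,\qquad \|\phi\|_2^2\le3\ell_j,\quad\|\phi\|_\infty\le1. \tag{12}$$

Messages cross an edge only when it is sampled. Values that arrive too late are replaced by zero. The load of a vertex is constant between its samplings, so it can perform all timed updates when it is next sampled. The algorithm is therefore endpoint-local. It uses $O(\log n)$ registers per incident edge.

**Theorem 4.2.** *Under Assumptions 1 and 2, let $C_0$ be large enough in terms of $A$. Then, for every $t\ge n^C\operatorname{gap}(0)$, the indexed algorithm satisfies*
$$\Pr\{\operatorname{gap}(t)>C(d/k)\log^3n\}\le n^{-A}.$$

**Proof:** We first analyze one period, conditionally on the past.

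*Step 1: communication.* Divide the period into slots of $Cnd\log n$ steps. With high probability, every edge is sampled in every slot. A level-$j$ epoch contains $\Omega(K\ell_j/(d\log n))$ slots. For large $C_0$, this exceeds twice the diameter in Lemma 4.1. Half a period contains more than $2n$ slots. Hence all passes finish in time.

*Step 2: the linear system.* Let $v_s$ receive ball $s$, and let $\xi_s$ be $\delta_{v_s}$ minus its conditional mean. A vertex receives a ball with conditional probability at most $2/n$. Thus $\langle g,\xi_s\rangle$ has conditional variance at most $2\|g\|_2^2/n$ and absolute value at most $2\|g\|_\infty$.

Let $\mathcal A$ be the adjacency matrix divided by $d$. Suppose that messages arrive in time and the projection is inactive. The mean flow induced by the term $mF_{uv}$ then equals the scheduled flow. Between resets,
$$\lambda_s=S\lambda_{s-1}+\xi_s,\qquad S=I-\frac2{Kn}(I-\mathcal A). \tag{13}$$

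Define an *ideal* process by (13), using the actual $\xi_s$, and compute its batches and flows exactly. Its variables are linear in the $\xi_s$, with deterministic coefficients. The matrices $S$ and $Q_j$ contract both the Euclidean and the supremum norm. Every entry of a positive power of $\mathcal A$ is at most $1/d$, so
$$\sum_{s<\tau_1}\|S^s\delta_v\|_2^2\le\sum_{s<\tau_1}\Big[\Big(1-\frac2{Kn}\Big)^{2s}+\frac1d\Big]\le2Kn. \tag{14}$$
Lemma 2.1 now gives $|\lambda(v)|\le C\sqrt{K\log n}$ w.h.p.

At any time, the contribution of each $\xi_s$ lies in the residual or in exactly one batch. Level $j$ holds at most three batches, each originating from at most $\tau_j$ steps. Batches that have completed level $J$ vanish, because every $\xi_s$ has zero sum.

For a batch at level $j$, the coefficient of $\xi_s$ at vertex $v$ is a convex combination of
$$S^{s'}Q_1\cdots Q_{j-1}\delta_v\qquad\text{and}\qquad S^{s'}Q_1\cdots Q_j\delta_v.$$
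Here $s'$ is the number of steps from $s$ to the end of its level-1 epoch. For $j\ge2$, the squared norm is at most $2/\ell_j$ by (11). For level 1, use (11) and (14).

Each level therefore contributes at most $CK$ to the sum of conditional variances. Consequently, w.h.p. the residual and the batches together have gap at most
$$\Gamma=C\sqrt K\log n\le C(d/\kappa)\log^2n\le C(d/k)\log^3n. \tag{15}$$

An edge belongs to at most one cluster tree at each level, and different levels move batches originating from disjoint steps. By (12), its total batch flow has conditional variances summing to at most
$$\frac2n\sum_j\tau_j\frac{3\ell_j}{\kappa^2\tau_j^2}=\frac{6J}{\kappa^2Kn^2}.$$
Its coefficients are bounded by $1/(\kappa\tau_1)$. Lemma 2.1 shows that its contribution to $m|F_{uv}|$ is w.h.p. at most $Cd\log n/(\kappa\sqrt K)$.

For large $C_0$, this quantity and $|\lambda(u)-\lambda(v)|/K$ are both at most $1/8$. The initial part contributes at most $m\cdot2n\Theta/T=1/8$.

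Call the period *good* if all these bounds hold at all its steps and every edge is sampled in every slot. In a good period, induction shows that the projection is inactive and the actual process equals the ideal one. Each period is bad with conditional probability at most $\delta$, where $\delta$ is any prescribed power of $1/n$.

*Step 3: all times.* Let $G_q$ be the gap after $q$ periods, and put $E_q=(G_q-\Gamma)_+$. During a good period $q$, the gap is at most $G_{q-1}+\Gamma$. At its end, the gap is at most $(G_{q-1}-\Theta)_++\Gamma$. Since $\Theta\ge2\Gamma$,
$$E_q\le(E_{q-1}-\Theta/2)_+\quad\text{in a good period},\qquad E_q\le E_{q-1}+T\quad\text{in a bad period}.$$

Let $q$ be the number of periods completed by time $t$. The hypothesis on $t$ gives $G_0\le q\Theta/4$. Suppose $E_q>0$. Let $j$ be the number of periods since $E$ was last zero, or let $j=q$ if it never was. If $b$ of these periods are bad, then
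$$bT>(j-b)\Theta/2-j\Theta/4.$$
Hence $b\ge1$ and $j\le bR'$, where $R'=8T/\Theta=128mn$. At least $b$ of the last $bR'$ periods are therefore bad. The probability that this happens for some $b$ is at most
$$\sum_{b\ge1}\binom{bR'}b\delta^b\le\sum_{b\ge1}(eR'\delta)^b.$$
Choosing $\delta$ small enough, we find that $E_q=0$ and the current period is good with probability at least $1-n^{-A}$. Then $\operatorname{gap}(t)\le2\Gamma$. □

**Remark 4.3.** Bansal and Feldheim (2022, Theorem 1.2) showed that, on a graph of edge connectivity exactly $k$, every strategy has gap $\Omega(d/k+\log n)$ with constant probability at large times. Their bound allows global information. Theorem 4.2 is thus within a factor $O(\log^3n)$ of the optimum on every regular graph. Theorem 3.1 is within a polylogarithmic factor whenever the edge connectivity is polylogarithmic.

## 5. Clock synchronization in gossip networks

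Consider agents that interact along uniformly random edges and have no other source of time. A *gossip clock* is an index-free, endpoint-local protocol in which every vertex stores an estimate $\theta_t(v)$ of $t/n$. Its error at time $t$ is $\max_v|\theta_t(v)-t/n|$.

Alistarh et al. (2021) built such clocks from greedy graphical allocation for use in population protocols. Their guarantee depends on the edge expansion and is polynomial on the cycle. The estimates of Section 3 remove this dependence.

**Theorem 5.1.** *Let Assumptions 1 and 2 hold.*

*(i) Run the algorithm of Section 3 with $K=d$ and $x_0=0$. At every time $t$, the clock (7) has error at most $Cd\log n$ with probability at least $1-n^{-A}$.*

*(ii) Fix $d$, and put $t'=t+\lfloor n\log n/8\rfloor$. For every gossip clock and every $t$, with probability $1-o(1)$ the error is at least $(\log n)/18$ at one of the times $t$ and $t'$.*

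**Proof:** Part (i) is (8), whose proof requires only $d\le K\le n^3$.

For (ii), take an independent set of at least $n/(d+1)$ vertices. Each of them is unsampled during $(t,t']$ with probability $(1-2/n)^{t'-t}=n^{-1/4+o(1)}$. These events are pairwise negatively correlated, because $1-4/n\le(1-2/n)^2$.

By Chebyshev's inequality, some vertex is unsampled with probability $1-o(1)$. Its estimate does not change, while the true time advances by at least $(\log n)/9$. □

**Example 5.2.** On the cycle, use a path as the spanning tree. Each vertex hosts at most two sites and keeps $O(\log n)$ registers. Without indices or any communication beyond the sampled edge, the vertices can know $t/n$ to within $O(\log n)$ and keep their loads within $O(\log^2n)$ of one another.

**Remark 5.3.** Clock synchronization is a noisy consensus problem with relative measurements. Bamieh et al. (2012) and Tegling et al. (2019) proved polynomial limits on the coherence of one-dimensional networks under spatially invariant linear feedback of fixed order. Theorem 5.1 lies outside that class. In particular, the order of its controller grows logarithmically with the network size.

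## 6. Conclusions

Two projected algorithms were proposed for graphical balanced allocation in which only the endpoints of the sampled edge communicate. They show that the polynomial gap of monotone local rules is not forced by locality. With auxiliary integral states, local decisions achieve a polylogarithmic gap on every connected regular graph of bounded degree. With ball indices, they come within a polylogarithmic factor of the global optimum on every regular graph. The same construction gives gossip clocks of optimal accuracy in bounded degree.

Several questions remain. We have not obtained the factor $d/k$ without ball indices, and we do not claim that the logarithmic exponents in the gap bounds are optimal. Both algorithms use labels computed beforehand from the graph. It would also be useful to determine the least memory that permits a polylogarithmic gap.
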